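\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}

\title[Bound states in open periodic media]{Absence of bound states in open periodic media in arbitrary dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be the acoustic, Maxwell or elasticity operator of a medium in $\R^l_x\times\R^m_y$ that is periodic in $x$, and homogeneous and isotropic for $|y|>R$. For $|y|\le R$ we allow Lipschitz obstacles and bounded measurable anisotropic coefficients. We prove that every eigenfunction with positive eigenvalue vanishes for $|y|>R$. This remains true after an arbitrary change of the medium in the region $|y|\le R$, $x\in\mathcal C$, where $\mathcal C$ is a closed convex cone containing no line. As a consequence, piecewise regular gratings, fibres and photonic crystal slabs have no bound states, and local defects, junctions of fibres and corners of slabs do not create any. We also prove that the positive spectrum of such a periodic medium is purely absolutely continuous.
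\end{abstract}

\maketitle

\section{Introduction and main results}

Let $l,m\geq1$ and $d=l+m$, and write points of $\R^d$ as $(x,y)\in\R^l\times\R^m$. Fix a lattice $\Gamma\subset\R^l$ and $R>0$. Let $\Omega\subset\R^d$ be an open set, $\Gamma$-periodic in $x$, with Lipschitz (possibly empty) boundary. We assume that $\Omega\cap\{|y|>R\}$ is a nonempty union of connected components of $\{|y|>R\}$. These components are called the \emph{ends}, and the rest of $\Omega$ is called the \emph{core}. There is one end if $m\geq 2$, and there are one or two if $m=1$.

Let $b$ be one of the operators
\[
bv=\nabla v,\qquad bv=\curl v\quad(d=3),\qquad bv=\tfrac12\left(\nabla v+(\nabla v)^T\right).
\]
The first acts on scalar functions, and the third maps vector fields to symmetric matrices. We give $b$ either its minimal or its maximal domain in $L^2(\Omega)$. These choices correspond to Dirichlet and Neumann type boundary conditions.

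Let $\rho$ and $g$ be $\Gamma$-periodic measurable Hermitian matrix functions on $\Omega$, bounded and uniformly positive definite. On each end we require $\rho$ and $g$ to be scalar constants, except that for the third operator $g\sigma=2\mu_0\sigma+\lambda_0(\operatorname{tr}\sigma)I$ with constants $\lambda_0,\mu_0$. The constants may depend on the end. Consider the self-adjoint operator
\begin{equation}\label{H}
H=\rho^{-1}b^*g\,b
\end{equation}
in $L^2(\Omega)$ with weight $\rho$. The three choices of $b$ describe acoustic, electromagnetic and elastic waves. We call $(\Omega,\rho,g)$ an \emph{open periodic medium}. Diffraction gratings, periodic fibres and photonic crystal slabs are examples.

Let $\mathcal C\subset\R^l$ be a closed convex cone that contains no line. Thus $\mathcal C$ may be $\{0\}$, a half-line if $l=1$, or a sector of opening less than $\pi$ if $l=2$. A \emph{perturbed medium} is an open set $\tilde\Omega$ with bounded, measurable, uniformly positive definite Hermitian coefficients $\tilde\rho,\tilde g$, such that for some $C,\delta>0$:
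\begin{enumerate}
\item the two media coincide in the region $|y|>R$;
\item in the region $\dist(x,\mathcal C)>C$, the sets $\tilde\Omega$ and $\Omega$ coincide and
\begin{equation}\label{decay}
|\tilde\rho-\rho|+|\tilde g-g|\leq Ce^{-\delta\dist(x,\mathcal C)}.
\end{equation}
\end{enumerate}
No decay or periodicity is required for $x\in\mathcal C$. Denote by $\tilde H$ the corresponding operator \eqref{H}, with the same type of boundary condition. The choice $\tilde H=H$ is allowed. A \emph{bound state} is an $L^2$ eigenfunction with positive eigenvalue.

For bounded scatterers, bound states are excluded by unique continuation and the following result \cite{Re}.

[{\bf Rellich's Theorem}]
Let $\lambda>0$. If $-\Delta v=\lambda v$ outside a ball and $v$ is square integrable, then $v=0$ outside that ball.

This does not apply to a periodic core, which is unbounded. A half-space carries many $L^2$ solutions of the Helmholtz equation, namely superpositions of evanescent waves, and guided waves are evanescent on the ends. A flat band of guided waves would produce bound states, and a defect might produce one in a gap between guided bands. This leads to the following problem.

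{\bf Problem 1.} Assume that unique continuation holds in the core.
\begin{enumerate}
\item Is the spectrum of $H$ in $(0,\infty)$ purely absolutely continuous?
\item Is $\tilde H$ free of bound states?
\end{enumerate}

Part 1 is the absolute continuity problem for open periodic waveguides; see \cite{Ku} for background. Filonov and Klopp solved it for Schr\"odinger operators \cite{FK1} and for Maxwell operators with smooth scalar coefficients \cite{FK2}. Frank and Shterenberg \cite{FS} and Frank \cite{Fr} treated a flat boundary with a periodic Robin condition. Hoang and Radosz \cite{HR} treated the related case of a line defect in a planar crystal. These works use Thomas's estimate at large imaginary quasimomentum \cite{Th}. That estimate is not available for general anisotropic or discontinuous leading coefficients, while actual photonic crystals are discontinuous. In the fully periodic setting, anisotropic coefficients have been handled under a reflection symmetry \cite{Fried} and generically \cite{Gen}.

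For Part 2, the known results concern waveguides that are invariant under all translations in $x$. Local defects of such waveguides were treated by Weder \cite{We}, by Bonnet-Ben Dhia, Dakhia, Hazard and Chorfi \cite{BDHC}, and by Hazard \cite{Ha}. Junctions were treated in \cite{BGH}, and homogeneous conical domains in \cite{BFHT}. In the scattering theory of locally perturbed periodic waveguides, the absence of bound states is imposed as a hypothesis and verified under a monotonicity condition on the refractive index \cite{Fu,Ki}. To our knowledge, Part 2 has been open even for the planar Helmholtz equation with a compactly supported defect.

We answer both parts affirmatively. Our first theorem requires no regularity of the coefficients.

\begin{theorem}\label{thm1}
Every bound state of $\tilde H$ vanishes on the ends.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The conclusion cannot be strengthened in this generality. For $d\geq3$, Filonov \cite{Fi} constructed a H\"older continuous $g$ with a compactly supported acoustic eigenfunction, and this example can be placed in the core.
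\item The ends are essential. In a crystal filling the whole space, local defects do create eigenvalues in spectral gaps \cite{FiK}.
\end{enumerate}
\end{remark}

We call a medium \emph{piecewise regular} if its domain is, up to a null set, a disjoint union of connected open sets $\Omega_1,\Omega_2,\ldots$ with the following properties.
\begin{enumerate}
\item On each $\Omega_i$, the coefficients are restrictions of positive definite coefficients on $\R^d$ which are constant or, for $b=\nabla$ and $b=\curl$, real and $C^1$.
\item Each $\Omega_i$ is joined by a finite chain of neighbours to a piece that meets an end. Two pieces are \emph{neighbours} if some ball in the domain meets both and is covered by them up to a null set.
\end{enumerate}
A dielectric slab with holes, suspended in air or lying on a substrate, is a typical example.

\begin{theorem}\label{thm2}
If the perturbed medium is piecewise regular, then $\tilde H$ has no positive eigenvalues.
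\end{theorem}

\begin{theorem}\label{thm3}
The operator $H$ has no singular continuous spectrum. If the periodic medium is piecewise regular, then the spectrum of $H$ in $(0,\infty)$ is purely absolutely continuous.
\end{theorem}

\begin{remark}
Theorem \ref{thm2} shows that a local defect in a photonic crystal slab is never a lossless cavity. For $l=1$ it also covers phase shifts, terminated gratings, and junctions of two periodic waveguides with unrelated periods. For $l=2$ it covers bent line defects, and a sector of one slab, of opening less than $\pi$, inserted in another slab.
\end{remark}

Our proof resembles in outline Liu's proof of the geometric Borg theorem \cite{Liu}. Liu examines a holomorphic branch of the Bloch variety in a special region, where most of its Laurent coefficients are forced to vanish. The identity theorem spreads this information to all quasimomenta, and translation by the dual lattice then produces all the other branches. The translation argument is also central to his proof of the irreducibility of the continuous Bloch variety \cite{Liu2}.

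In \cite{Liu} the special region lies near complex infinity and is analyzed by perturbation theory. In our proof it is the light cone, which is a ball of \emph{real} quasimomenta. The role of the Laurent coefficients is played by the amplitudes of the diffraction orders on the ends. Inside the light cone, the amplitude of order zero vanishes by conservation of energy, whatever the core is. We continue this vanishing to all quasimomenta. The translates of the light cone by the dual lattice then remove every other order.

The principle that analyticity carries vanishing from propagating to evanescent components is due, for translation invariant waveguides, to the works \cite{We,BDHC,Ha} cited above. A related argument for bulk crystals is due to Kuchment and Vainberg \cite{KV}. The continuation of quasi-periodic outgoing Green functions is classical \cite{Wi}.

The new difficulty in the periodic case is that all diffraction orders are coupled, and no explicit modal transform is available. Moreover, at a threshold one order may start to propagate while another stops. The outgoing problems on the two sides are then not analytic continuations of each other. We therefore continue an overdetermined problem, in which the vanishing of the propagating amplitudes is one of the equations. The argument needs holomorphy on only one side of the real axis, which is why arbitrary perturbations over $\mathcal C$ are allowed.

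We note what is not covered. The medium must be exactly homogeneous on the ends, whereas \cite{FK1,FK2} allow superexponentially decaying tails. For $l\geq2$, we do not treat a defect along a full straight line. We also make no claim on the singular continuous spectrum of $\tilde H$.

Section \ref{S2} sets up the Floquet transform and two facts from complex analysis. Section \ref{S3} studies the radiation amplitudes. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{S4}, and Theorem \ref{thm3} in Section \ref{S5}.

\section{Basics}\label{S2}

Let $D=-i\nabla$, and define
\[
A(D)=\begin{pmatrix}0&b^*\\ b&0\end{pmatrix},\qquad
B=\begin{pmatrix}\rho&0\\0&g^{-1}\end{pmatrix},\qquad M=B^{-1}A(D),
\]
with $\Dom M=\Dom b\oplus\Dom b^*$. The symbol $A(\xi)$ is linear in $\xi\in\C^d$ and Hermitian for real $\xi$. The operator $M$ is self-adjoint for the inner product $\langle u,u'\rangle=\int Bu\cdot\overline{u'}$. Its square is block diagonal with first block $H$. If $Hv=\omega^2v$ and $\omega>0$, then
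\begin{equation}\label{first}
u=(v,\omega^{-1}g\,bv)\quad\text{satisfies}\quad Mu=\omega u.
\end{equation}
Multiplication by a smooth bounded scalar function $\varphi$ with bounded gradient preserves $\Dom M$, and $[M,\varphi]=B^{-1}A(D\varphi)$ is a bounded multiplication operator.

Let $\T=\R^l/\Gamma$ and $X=\Omega/\Gamma\subset\T\times\R^m$. Let $\Gamma^*$ be the dual lattice, so that $e^{in\cdot x}$, $n\in\Gamma^*$, are the characters of $\T$. The Floquet transform
\[
u(k)(x,y)=\sum_{\gamma\in\Gamma}e^{-ik\cdot(x+\gamma)}u(x+\gamma,y)
\]
of $u\in L^2(\Omega)$ belongs to $L^2(X)$ for almost every $k\in\R^l$. It identifies $M$ with the direct integral, over a cell of $\Gamma^*$, of the operators
\[
M(k)=B^{-1}A(D_x+k,D_y)
\]
on $X$ (see, e.g., \cite{Ku}). They have a common domain $\mathcal D$ and are self-adjoint for real $k$. For complex vectors we write $\xi^2=\sum_i\xi_i^2$.

\begin{lemma}\label{hardy}
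Let $\theta\in\R^l\setminus\{0\}$ and $(1+e^{\theta\cdot x})f\in L^2(\Omega)$. For almost every line $k(t)=k_0+t\theta$, $k_0\perp\theta$, there is a holomorphic $L^2(X)$-valued function on $0<\Ima t<1$ whose nontangential limit is $f(k(t))$ for almost every real $t$.
\end{lemma}

\begin{proof}
For $s\in\R^l$, let
\[
F(s)=\sum_{\gamma\in\Gamma}e^{-|s-x-\gamma|^2/4}f(x+\gamma,y)\in L^2(X).
\]
By the Cauchy--Schwarz inequality, $(1+e^{\theta\cdot s})F\in L^2(\R^l;L^2(X))$. The Fourier transform of $F$ is a nonzero constant times $e^{-k^2}f(k)$. Take this transform first in the variables orthogonal to $\theta$. By the theorems of Plancherel and Fubini, for almost every $k_0$,
\[
e^{-k(t)^2}f(k(t))=\int_\R e^{-it\tau}\psi(\tau)\,d\tau,\qquad (1+e^\tau)\psi\in L^2(\R;L^2(X)).
\]
The integral over $\tau>0$ is holomorphic for $\Ima t<1$. The integral over $\tau<0$ lies in the Hilbert space valued Hardy class $H^2$ of the upper half-plane, so it converges nontangentially to its boundary function almost everywhere.
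\end{proof}

A bounded operator $S:\mathcal X\to\mathcal Y$ between Hilbert spaces is \emph{left Fredholm} if it has finite dimensional kernel and closed range. Equivalently,
\begin{equation}\label{seq}
u_j\rightharpoonup0\ \text{ and }\ Su_j\to0\quad\Longrightarrow\quad u_j\to0.
\end{equation}
This property is preserved when further bounded components are added to $S$. The dimension of the kernel is upper semicontinuous on the set of such operators.

Let $S(\zeta)$ be a holomorphic family of left Fredholm operators near $\zeta_0\in\C^q$. Let $K=\ker S(\zeta_0)$, and let $\Pi$ be the orthogonal projection onto the range of $S(\zeta_0)$. Then $J(\zeta)=(\Pi S(\zeta)|_{K^\perp})^{-1}\Pi$ is holomorphic near $\zeta_0$. The formula $u=v-J(Sv-\phi)$ gives a bijection between the solutions of $S(\zeta)u=\phi$ and the solutions of
\begin{equation}\label{schur}
\bigl(I-S(\zeta)J(\zeta)\bigr)\bigl(S(\zeta)v-\phi\bigr)=0,\qquad v\in K.
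\end{equation}

\begin{lemma}\label{rank}
Let $U\subset\C$ be open, with $U_+=U\cap\{\Ima t>0\}$ connected. Let $S(t)$, $t\in U$, be a holomorphic family of left Fredholm operators. Let $\phi:U_+\to\mathcal Y$ be holomorphic, with nontangential limits $\phi(t)$ at almost every $t\in U\cap\R$. Then
\begin{equation}\label{dim}
\dim\{(u,c)\in\mathcal X\oplus\C:\ S(t)u=c\,\phi(t)\}
\end{equation}
takes the same value for almost every $t\in U\cap\R$.
\end{lemma}

\begin{proof}
Take a small disc $O$ centred at a point of $U$ with $\Ima t\geq0$. By \eqref{schur}, the number \eqref{dim} is the dimension of the kernel of a map $F(t):K\oplus\C\to\mathcal Y$. This map is holomorphic in $O\cap U_+$ and converges nontangentially to $F(t)$ at almost every $t\in O\cap\R$.

Let $r$ be the maximal rank of $F$ in $O\cap U_+$. All minors of order $r+1$ vanish identically, and so do their boundary values. Some minor of order $r$ does not vanish identically. Its zeros in $O\cap U_+$ are isolated. Its boundary values are nonzero almost everywhere, by the Luzin--Privalov theorem: a holomorphic function with zero nontangential limits on a set of positive measure is zero.

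Thus \eqref{dim} has a single value outside a discrete subset of $O\cap U_+$ and a null subset of $O\cap\R$. Since $U_+$ is connected, this value does not depend on $O$.
\end{proof}

\section{Radiation amplitudes}\label{S3}

We label the ends by $\nu$. Let $B_\nu$ be the value of $B$ on the end $\nu$. Let $\mathsf M_\nu(\xi)=B_\nu^{-1}A(\xi)$, and let $M_\nu(k)=\mathsf M_\nu(D_x+k,D_y)$, acting on all of $\T\times\R^m$ with weight $B_\nu$.

For real $\xi$, the matrix $\mathsf M_\nu(\xi)$ is self-adjoint for this weight. By isotropy, its nonzero eigenvalues are $\pm c_j|\xi|$, where $c_j=c_{\nu,j}>0$ are the one or two distinct wave speeds. Set
\[
P_\nu(\xi,\omega)=\prod_j\left(\xi^2-\omega^2/c_j^2\right).
\]
The polynomial $q(s)=sP_\nu(\xi,s)$ annihilates $\mathsf M_\nu(\xi)$ for real $\xi$, and hence for complex $\xi$. For $\omega\ne0$, let $N_\nu(\xi,\omega)$ be the value of the polynomial $\frac{q(\omega)-q(s)}{\omega(s-\omega)}$ at $s=\mathsf M_\nu(\xi)$. Then $N_\nu$ is a polynomial in $\xi$, and
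\begin{equation}\label{NP}
(\mathsf M_\nu(\xi)-\omega)N_\nu=N_\nu(\mathsf M_\nu(\xi)-\omega)=P_\nu I,\qquad
\frac1{P_\nu}=\sum_j\frac{\gamma_j(\omega)}{\xi^2-\omega^2/c_j^2},
\end{equation}
where the $\gamma_j$ are holomorphic for $\omega\neq0$. If $\xi$ is real and $c_j|\xi|=\omega$, then $\omega$ is a simple root of $q$. In that case $N_\nu(\xi,\omega)$ is $-q'(\omega)/\omega$ times the eigenprojection of $\mathsf M_\nu(\xi)$ for the eigenvalue $\omega$.

A \emph{channel} is a triple $\alpha=(\nu,n,j)$ with $n\in\Gamma^*$. Define
\[
z_\alpha(k,\omega)=\omega^2/c_{\nu,j}^2-(k+n)^2.
\]
A point $(k,\omega)\in\R^l\times(0,\infty)$ is \emph{regular} if no $z_\alpha$ vanishes. At such a point, $\alpha$ is \emph{open} if $z_\alpha>0$ and \emph{closed} if $z_\alpha<0$. Only finitely many channels are open.

We choose square roots $p_\alpha$ of $z_\alpha$ on the Riemann surface of the logarithm. At a regular point there are two standard choices, marked by $+$ (outgoing) and $-$ (incoming):
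\begin{equation}\label{pm}
\arg p_\alpha^\pm=\tfrac\pi2\ \ (\alpha\text{ closed}),\qquad
\arg p_\alpha^+=0,\ \ \arg p_\alpha^-=\pi\ \ (\alpha\text{ open}).
\end{equation}
A \emph{branch} is the analytic continuation of one of these choices to a bounded simply connected domain, in $\C^{l+1}$ or in a complex line, on which $\omega$ and all $z_\alpha$ are nonzero. On such a domain $\Rea z_\alpha<0$, and hence $0<\arg p_\alpha<\pi$, for all but finitely many $\alpha$.

The function
\[
E_p(y)=\frac i4\Bigl(\frac{p}{2\pi|y|}\Bigr)^{m/2-1}H^{(1)}_{m/2-1}(p|y|)
\]
is a fundamental solution of $-\Delta-p^2$ in $\R^m$ and is entire in $\log p$. For $0<\arg p<\pi$ its Fourier transform is $(\eta^2-p^2)^{-1}$. Let $h=\sum_nh_n(y)e^{in\cdot x}\in L^2(\T\times\R^m)$ have compact support. On a branch, we define $G_\nu h$ by its Fourier coefficients
\begin{equation}\label{G}
(G_\nu h)_n=\sum_j\gamma_j(\omega)\,N_\nu(k+n,D_y,\omega)\,(E_{p_\alpha}*h_n),\qquad \alpha=(\nu,n,j).
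\end{equation}
The \emph{amplitude} of $h$ in the channel $\alpha$ is the element of $L^2(S^{m-1})$ given by
\[
a_\alpha(h)(\sigma)=N_\nu(k+n,p_\alpha\sigma,\omega)\int_{\R^m}e^{-ip_\alpha\sigma\cdot y}h_n(y)\,dy.
\]
The condition $a_\alpha(h)=0$ does not depend on the choice of the root $p_\alpha$.

\begin{lemma}\label{green}
On any branch, $(M_\nu(k)-\omega)G_\nu h=h$. For each $L$, $G_\nu$ defines a holomorphic family of bounded operators on $L^2(\T\times\{|y|<L\})$. If $k$ is real, $\omega$ is not real and $0<\arg p_\alpha<\pi$ for all $\alpha$, then $G_\nu=(M_\nu(k)-\omega)^{-1}$.
\end{lemma}

\begin{proof}
The first and last statements follow from \eqref{NP}. The convolution kernel in \eqref{G} is holomorphic in the parameters as a distribution. So it suffices to prove locally uniform operator bounds.

Let $\xi=(k+n,\eta)$ with $\eta$ real and $|n|+|\eta|$ large, and let $s=\sqrt{\xi^2}$. Then $|s|\geq|\xi|/2$. The matrix $\mathsf M_\nu(\xi)/s$ is bounded and is annihilated by a fixed polynomial with simple roots $0,\pm c_j$. Its eigenprojections are therefore bounded. The numbers $0,\pm c_js$ stay away from $\omega$, so $(\mathsf M_\nu(\xi)-\omega)^{-1}$ is uniformly bounded. For large $|n|$, \eqref{G} is the Fourier multiplier with this symbol, which gives a bound uniform in $n$.

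Fix one of the finitely many remaining $n$. Take $\varphi\in C_c^\infty(\R^m)$ equal to $1$ on a large ball, and let $Q$ be the bounded multiplier with symbol $(1-\varphi(\eta))(\mathsf M_\nu(\xi)-\omega)^{-1}$. Let $\mathcal K$ be the convolution kernel of the difference between \eqref{G} and $Q$. By \eqref{NP},
\[
P_\nu(k+n,D_y,\omega)\mathcal K=N_\nu(k+n,D_y,\omega)\check\varphi.
\]
This is an elliptic equation with smooth right side. Hence $\mathcal K$ is smooth, with bounds on compact sets that are locally uniform in the parameters.
\end{proof}

\begin{lemma}\label{zero}
Assume that $h$ is supported in $|y|\leq L$ and $a_\alpha(h)=0$. Then the term of \eqref{G} with index $\alpha$ vanishes for $|y|>L$ and does not depend on the choice of the root $p_\alpha$.
\end{lemma}

\begin{proof}
Write $p=p_\alpha$ and $w=N_\nu(k+n,D_y,\omega)h_n$. This is a distribution supported in $|y|\leq L$, and $\hat w(p\sigma)=0$ for all $\sigma\in S^{m-1}$. Integrate against a spherical harmonic $Y$ of degree $\ell$. We find that $w$ annihilates $|y|^{1-m/2}J_{\ell+m/2-1}(p|y|)Y(y/|y|)$. For $m=1$ these functions are multiples of $\cos py$ and $\sin py$.

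Every solution of $(\Delta+p^2)\phi=0$ in a ball centred at $0$ is a series of such functions, converging locally with all derivatives. So $w$ annihilates every solution defined in a ball of radius greater than $L$. Apply this to $E_p(y-\cdot)$ with $|y|>L$, and to $(E_p-E_{p'})(y-\cdot)$ with $y$ arbitrary, where $p'$ is another root.
\end{proof}

At a regular point, denote by $G_\nu^\pm$ the operators given by \eqref{pm}.

\begin{lemma}\label{flux}
Let $(k,\omega)$ be regular and let $h$ have compact support. There are constants $\kappa_\alpha>0$ such that
\begin{equation}\label{power}
\pm\Ima\langle G_\nu^\pm h,h\rangle=\sum_{\alpha=(\nu,n,j)\ \mathrm{open}}\kappa_\alpha\|a_\alpha(h)\|^2,
\end{equation}
where all norms use the weight $B_\nu$. If $(M_\nu(k)-\omega)w=h$ for some $w\in L^2$, then $w=G_\nu^\pm h$, and $a_\alpha(h)=0$ for all open $\alpha=(\nu,n,j)$.
\end{lemma}

\begin{proof}
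By Lemma \ref{green}, $G_\nu^\pm h$ is the limit in $L^2_{\rm loc}$ of $(M_\nu(k)-\omega\mp i\epsilon)^{-1}h$ as $\epsilon\downarrow0$. Take the Fourier transform and diagonalize $\mathsf M_\nu(\xi)$. The imaginary part concentrates on the sets $\{\eta:c_j|(k+n,\eta)|=\omega\}$. These are the spheres $\eta^2=z_\alpha$ with $\alpha$ open, and they are regular level sets. On each of them, $N_\nu$ is a nonzero constant times the relevant eigenprojection. This gives \eqref{power}.

The spheres have measure zero, so $\omega$ is not an eigenvalue of $M_\nu(k)$. Therefore
\[
(M_\nu(k)-\omega\mp i\epsilon)^{-1}h=w\pm i\epsilon(M_\nu(k)-\omega\mp i\epsilon)^{-1}w\longrightarrow w.
\]
Since $\langle w,h\rangle$ is real, \eqref{power} gives the last assertion.
\end{proof}

We now couple the ends to the core. Let $\chi_\nu(y)$ be a smooth real function, supported in the end $\nu$ and equal to $1$ on its part $|y|\geq R+1$. Let $X_2=X\cap\{|y|<R+2\}$, and let
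\[
\mathcal X=\Bigl\{u\in L^2(X_2):\ A(D)u\in L^2(X_2),\ \Bigl(1-\sum_\nu\chi_\nu\Bigr)u\in\mathcal D\Bigr\},
\]
with the graph norm of $A(D)$. For $u\in\mathcal X$ put
\[
h_\nu(u)=[M,\chi_\nu]u,\qquad a_\alpha(u)=a_\alpha(h_\nu(u))\quad\text{for }\alpha=(\nu,n,j).
\]
The source $h_\nu(u)$ is supported in $R\leq|y|\leq R+1$. Extending $\chi_\nu u$ by zero, we define on any branch
\[
T(k,\omega)u=\Bigl((M(k)-\omega)u,\ \bigl(\chi_\nu u-G_\nu h_\nu(u)\bigr)_\nu\Bigr).
\]
The first component lies in $L^2(X_2)$ and the others in $L^2(\T\times\{|y|<R+2\})$. The families $T$ and $a_\alpha$ are holomorphic. At regular points we write $T^\pm$ for the operators given by \eqref{pm}.

\begin{lemma}\label{fred}
On any branch, $T(k,\omega)$ is left Fredholm.
\end{lemma}

\begin{proof}
We verify \eqref{seq}. Suppose that $u_j\rightharpoonup0$ and $Tu_j\to0$. Lift $u_j$ to $\Omega$ and write $e^{ik\cdot x}u_j=(v_j,w_j)$. In $L^2$ of bounded subsets of $\Omega\cap\{|y|<R+2\}$, the sequences $v_j,w_j,bv_j,b^*w_j$ tend weakly to zero, and
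\begin{equation}\label{two}
b^*w_j-\omega\rho v_j\to0,\qquad bv_j-\omega g^{-1}w_j\to0.
\end{equation}
Let $\varphi\geq0$ be smooth and compactly supported in a small open set $O\subset\{|y|<R+2\}$ such that $\Omega'=\Omega\cap O$ is a Lipschitz domain.

For the first and third choices of $b$, $\varphi v_j$ is bounded in $H^1(\Omega')$; for the third this is Korn's inequality. Hence $\varphi v_j\to0$ in $L^2$.

For $b=\curl$, after exchanging $v_j$ and $w_j$ if necessary, we may assume that $b$ has the minimal domain. Decompose $\varphi v_j=r_j+\nabla\phi_j$, with $\phi_j\in H^1_0(\Omega')$ and $\operatorname{div}r_j=0$. Then $r_j\to0$ in $L^2$, because $H_0(\curl)\cap H(\operatorname{div})$ is compactly embedded in $L^2$ on bounded Lipschitz domains \cite{Pi}. Since $\curl w_j$ is orthogonal to $\nabla\phi_j$, \eqref{two} gives
\[
\omega\int\varphi\rho v_j\cdot\bar v_j=\int\curl w_j\cdot\bar r_j+o(1)\to0.
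\]

So in all cases $v_j\to0$ locally, up to $\partial\Omega$. By \eqref{two} again,
\[
\omega\int\varphi g^{-1}w_j\cdot\bar w_j=\int b(\varphi v_j)\cdot\bar w_j+o(1)=\int\varphi v_j\cdot\overline{b^*w_j}+o(1)\to0.
\]
Thus $u_j\to0$ in $L^2(X\cap\{|y|\leq R+1\})$, and $h_\nu(u_j)\to0$. The components of $T$ indexed by $\nu$ then give $u_j\to0$ in $L^2(X_2)$. The first component gives $A(D)u_j\to0$.
\end{proof}

\begin{lemma}\label{conserve}
Let $(k,\omega)$ be regular. If $T^+u=0$ or $T^-u=0$, then $a_\alpha(u)=0$ for every open $\alpha$.
\end{lemma}

\begin{proof}
The function $\psi=1-\sum_\nu\chi_\nu^2$ on $X$ is supported in $|y|\leq R+1$. Take $\tilde\psi(y)$ smooth, compactly supported in $|y|<R+2$, and equal to $1$ near $\{|y|\leq R+1\}$. Both $\psi u$ and $\tilde\psi u$ belong to $\mathcal D$. By self-adjointness,
\[
\langle[M,\psi]u,u\rangle=\langle(M(k)-\omega)\psi u,\tilde\psi u\rangle=\langle\psi u,[M,\tilde\psi]u\rangle=0.
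\]
The left side equals $-2\sum_\nu\langle h_\nu(u),\chi_\nu u\rangle$, and $\chi_\nu u=G_\nu^\pm h_\nu(u)$. Now apply \eqref{power}.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{S4}

We first prove a version of Rellich's theorem for the periodic medium.

\begin{theorem}\label{thm4}
Let $\omega>0$, $u\in\Dom M$ and $f=(M-\omega)u$. Assume that $f$ vanishes on the ends, and that $e^{\theta_i\cdot x}f\in L^2$ for all vectors of some basis $\theta_1,\ldots,\theta_l$ of $\R^l$. Then $u$ vanishes on the ends.
\end{theorem}

\begin{proof}[\bf Proof of Theorem \ref{thm4}]
We fix $\omega$ and omit it from the notation. Set $\phi(k)=(f(k),0)$. Let $\mathcal G$ be the set of regular $k$ for which $u(k)\in\mathcal D$ and $(M(k)-\omega)u(k)=f(k)$, with $f(k)=0$ on the ends. Its complement has measure zero. For $k\in\mathcal G$,
\[
(M_\nu(k)-\omega)\chi_\nu u(k)=h_\nu(u(k)).
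\]
By Lemma \ref{flux}, $\chi_\nu u(k)=G_\nu^\pm h_\nu(u(k))$ on $\T\times\R^m$, and
\begin{equation}\label{true}
T^\pm(k)u(k)=\phi(k),\qquad a_\alpha(u(k))=0\ \text{ for all open }\alpha.
\end{equation}

Fix a channel $\beta$. Let $\mathcal A$ be the set of $k\in\mathcal G$ for which there is $(v,c)\in\mathcal X\oplus\C$ with
\begin{equation}\label{active}
T^\pm(k)v=c\,\phi(k),\qquad a_\alpha(v)=0\ \text{ for all open }\alpha,\qquad a_\beta(v)\neq0.
\end{equation}
By Lemma \ref{zero}, the two signs give the same condition. It says that the kernel of a left Fredholm operator becomes smaller when the component $a_\beta$ is added. By upper semicontinuity of the two dimensions, $\mathcal A$ is measurable. We will show that $\mathcal A$ is a null set.

Let $\theta$ be one of the $\theta_i$. Almost every line $k(t)=k_0+t\theta$ has the following three properties: the conclusion of Lemma \ref{hardy} holds; $k(t)\in\mathcal G$ for almost every real $t$; and all real zeros of the quadratic polynomials $z_\alpha(k(t))$ are simple. Fix such a line. These real zeros, together with the integers, cut $\R$ into a locally finite family of bounded open intervals.

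\smallskip
\noindent{\bf Claim.} Let $I$ and $I'$ be two of these intervals with a common endpoint $t_*$. If $k(t)\in\mathcal A$ for a subset of $I$ of positive measure, then $k(t)\in\mathcal A$ for almost every $t\in I'$.
\smallskip

Let
\[
U=\{t:\ \Rea t\in I\cup\{t_*\}\cup I',\ |\Ima t|<\epsilon\}\setminus\{t_*-is:s\geq0\}.
\]
This domain is simply connected. For small $\epsilon\in(0,1)$, no $z_\alpha(k(t))$ vanishes on it. Choose the sign $+$ if $I'$ lies to the right of $I$, and the sign $-$ otherwise. Continue the corresponding roots \eqref{pm} from $I$ to a branch on $U$. Let $\mathcal O$ be the finite set of channels that are open on $I$, and define
\[
S(t)=\bigl(T(k(t)),\ (a_\alpha)_{\alpha\in\mathcal O}\bigr),\qquad S_\beta(t)=\bigl(S(t),a_\beta\bigr).
\]
By Lemma \ref{fred}, these are holomorphic families of left Fredholm operators on $U$. Apply Lemma \ref{rank} to each of them, with right side $\phi(k(t))$ supplemented by zeros. Let $r$ and $r_\beta$ be the resulting dimensions. The hypothesis on $I$ gives $r>r_\beta$. Hence, for almost every $t\in I'$, there is $(v,c)$ with
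\begin{equation}\label{cont}
T(k(t))v=c\,\phi(k(t)),\qquad a_\alpha(v)=0\ \ (\alpha\in\mathcal O),\qquad a_\beta(v)\neq0,
\end{equation}
where $T$ is taken on the continued branch.

We compare this branch on $I'$ with the standard choice of the same sign. If $z_\alpha(k(t_*))\ne0$, the two roots agree. Suppose that $\alpha$ is closed on $I$ and open on $I'$. Its zero at $t_*$ is simple, and we pass above $t_*$. So $\arg z_\alpha$ moves from $\pi$ to $0$ when we go to the right, and from $\pi$ to $2\pi$ when we go to the left. By our choice of sign, the two roots agree again.

The remaining channels are open on $I$ and closed on $I'$. For them the continued root gives a growing wave. However, they belong to $\mathcal O$, so their amplitudes vanish in \eqref{cont}. By Lemma \ref{zero}, changing these roots does not affect $Tv$. We conclude that
\[
T^\pm(k(t))v=c\,\phi(k(t)).
\]
We may assume that $k(t)\in\mathcal G$. Then \eqref{true} gives $T^\pm(k(t))\bigl(v-c\,u(k(t))\bigr)=0$. By Lemma \ref{conserve} and \eqref{true}, $a_\alpha(v)=0$ for every channel that is open on $I'$. Thus \eqref{active} holds, and the Claim follows.

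Applying the Claim repeatedly in both directions, we see that the indicator function of $\mathcal A$ is almost everywhere constant on our line. Hence its distributional derivative along each $\theta_i$ is zero, and $\mathcal A$ is either null or of full measure. Write $\beta=(\nu,n,j)$. On the ball $|k+n|<\omega/c_{\nu,j}$ the channel $\beta$ is open, so \eqref{active} is impossible there. Therefore $\mathcal A$ is null.

By \eqref{true}, the pair $(u(k),1)$ satisfies the first two conditions of \eqref{active}. It follows that $a_\beta(u(k))=0$ for almost every $k$. There are countably many channels, so for almost every $k$ all amplitudes of $u(k)$ vanish. By Lemma \ref{zero}, $\chi_\nu u(k)=G_\nu^+h_\nu(u(k))$ vanishes for $|y|>R+1$. Hence so does $u$.

Finally, \eqref{NP} gives $P_\nu(D,\omega)u=0$ on the end $\nu$. So $u$ is real analytic on this connected set, and vanishes on all of it.
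\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Let $\tilde Hv=\omega^2v$ with $\omega>0$. Define $\tilde B$ from the perturbed coefficients. By \eqref{first}, $\tilde u=(v,\omega^{-1}\tilde g\,bv)$ satisfies $A(D)\tilde u=\omega\tilde B\tilde u$.

Choose a smooth bounded $\varphi$ with bounded gradient that equals $1$ near the set $\{\dist(x,\mathcal C)\leq C,\ |y|\leq R\}$ and is supported in $\{\dist(x,\mathcal C)\leq C+1,\ |y|\leq R+1\}$. The two domains coincide near the support of $1-\varphi$. Hence $u=(1-\varphi)\tilde u$ belongs to $\Dom M$, and
\[
f=(M-\omega)u=\omega B^{-1}(\tilde B-B)u-B^{-1}A(D\varphi)\tilde u.
\]
This function vanishes for $|y|>R+1$. By \eqref{decay}, $e^{\delta\dist(x,\mathcal C)}f\in L^2$.

Since $\mathcal C$ contains no line, the cone $\{\theta:\theta\cdot x\leq0\text{ for all }x\in\mathcal C\}$ has nonempty interior. It therefore contains a basis $\theta_1,\ldots,\theta_l$ with $|\theta_i|\leq\delta$, and then $\theta_i\cdot x\leq\delta\dist(x,\mathcal C)$ for all $x$. Theorem \ref{thm4}, with $R+1$ in place of $R$, shows that $\tilde u=0$ for $|y|>R+1$. Since $P_\nu(D,\omega)\tilde u=0$ on each end, $\tilde u$ is analytic there and vanishes for $|y|>R$.
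\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
We use the following unique continuation property. Suppose that the coefficients on a connected open set are constant or, for $b=\nabla$ and $b=\curl$, real and $C^1$. Then a solution of $b^*gbv=\lambda\rho v$, $\lambda>0$, that vanishes on a nonempty open subset vanishes identically.

For constant coefficients this follows from analyticity. In the case $b=\curl$ we have $\operatorname{div}(\rho v)=0$, so $v$ is an eigenfunction, with weight $\rho$, of the elliptic operator $\curl g\curl-\rho\nabla\operatorname{div}\rho$. For $C^1$ coefficients the property is proved in \cite{AKS} for $b=\nabla$, and in \cite{EY} for the Maxwell system, whose solutions then lie in $H^1_{\rm loc}$.

We pass between pieces as in \cite{BCT}. Let $v$ be a bound state of $\tilde H$. By Theorem \ref{thm1}, $v$ vanishes on every piece that meets an end. Suppose that $v=0$ on a piece $\Omega'$. Let $\Omega''$ be a neighbour, and let $O$ be the ball in the definition. Since $v$ and $bv$ vanish on $O\cap\Omega'$, the function $v$ solves in all of $O$ the equation with the extended coefficients of $\Omega''$. Hence $v=0$ on $O$, and then on $\Omega''$. By induction along chains, $v=0$.
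\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{S5}

Let $\Sigma\subset\R^l\times(0,\infty)$ consist of the points that are not regular, together with the regular points at which $T^+$ is not injective. Near a regular point we use the branch that continues $T^+$. On this branch, for real $k$ and small $\Ima\omega>0$, we have $G_\nu=(M_\nu(k)-\omega)^{-1}$ by Lemma \ref{green}.

\begin{lemma}\label{analytic}
The set $\Sigma$ is contained in a countable union of real analytic hypersurfaces.
\end{lemma}

\begin{proof}
Let $k$ be real, $\Ima\omega>0$ small, and $T(k,\omega)u=0$. Extend $u$ to the end $\nu$ by $G_\nu h_\nu(u)$. We obtain an element of $\mathcal D$ in the kernel of $M(k)-\omega$, so $u=0$. Thus $T$ is injective at these points.

By \eqref{schur}, near a regular point of $\Sigma$ there is a holomorphic minor, not identically zero, that vanishes wherever $T$ is not injective. The points that are not regular lie in the zero sets of the $z_\alpha$. So $\Sigma$ is covered by the zero sets of countably many nonzero real analytic functions on connected open sets. We may take these functions real valued. The zero set of such a function $\Phi$ is covered by the hypersurfaces $\{\partial^\mu\Phi=0,\ \nabla\partial^\mu\Phi\neq0\}$, where $\mu$ runs over multi-indices.
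\end{proof}

\begin{lemma}\label{lap}
Let $\omega_0>0$ and $(k,\omega_0)\notin\Sigma$. Then the spectrum of $M(k)$ is purely absolutely continuous in an interval around $\omega_0$.
\end{lemma}

\begin{proof}
The operator $T(k,\omega_0)$ is injective with closed range. Hence $\|u\|_{\mathcal X}\leq C\|T(k,\omega)u\|$ for all $\omega$ in a small disc around $\omega_0$. Let $h\in L^2(X)$ have bounded support. For $\omega$ in the upper half of the disc, let $u=(M(k)-\omega)^{-1}h$. Then
\begin{equation}\label{ext}
\chi_\nu u=G_\nu\bigl(h_\nu(u)+\chi_\nu h\bigr),\qquad T(k,\omega)u=\bigl(h,(G_\nu\chi_\nu h)_\nu\bigr).
\end{equation}
By Lemma \ref{green} and the second identity in \eqref{ext}, $\|u\|_{\mathcal X}$ is bounded uniformly in $\omega$. By the first identity, $u$ is uniformly bounded in $L^2$ of the support of $h$. So $\langle(M(k)-\omega)^{-1}h,h\rangle$ is bounded, and the spectral measure of $h$ has a bounded density near $\omega_0$. The interval does not depend on $h$, and such $h$ are dense.
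\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
We argue as in \cite{FK1}. Apply Sard's theorem to the projection $(k,\omega)\mapsto k$ on each hypersurface of Lemma \ref{analytic}. Outside a null set of $k$, the set $\Sigma$ is then covered by countably many graphs $\omega=\omega_i(k)$ of real analytic functions on balls. Let $Z_0$ be the countable set of values of those $\omega_i$ that are constant.

Let $Z\subset(0,\infty)\setminus Z_0$ be a Borel set of measure zero. The preimage of $Z$ under a nonconstant real analytic function on a ball is a null set. Hence, for almost every $k$, the set $\{k\}\times Z$ does not meet $\Sigma$. By Lemma \ref{lap}, the spectral projection of $M(k)$ on $Z$ is zero for these $k$. So the spectral projection of $M$ on $Z$ is zero.

It follows that the singular part of $M$ in $(0,\infty)$ is carried by the countable set $Z_0$. The map $(v,w)\mapsto(v,-w)$ conjugates $M$ to $-M$, so $M$ has no singular continuous spectrum. The same is then true of $M^2$ and of its block $H$. If the medium is piecewise regular, Theorem \ref{thm2} with $\tilde H=H$ excludes positive eigenvalues. This completes the proof.
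\end{proof}

\end{document}
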